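# GLOBAL EXISTENCE AND SHARP DECAY RATES FOR COMPRESSIBLE MAGNETOHYDRODYNAMIC FLOWS WITHOUT RESISTIVITY AND HEAT CONDUCTION IN THREE SPACE DIMENSIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** A uniform magnetic field is shown to be globally stable for the compressible viscous MHD equations in $\mathbb R^3$ with neither resistivity nor heat conduction. The perturbation is small and localized, no symmetry or admissibility condition is imposed, and the isentropic system is included. The perturbations of pressure, velocity and magnetic field decay like $(1+t)^{-1/4}$ in $H^5$, and this rate is sharp. The tools are a frequency-wise estimate of the Green's function, time-weighted energy estimates, and a conversion of the spatial localization of the non-decaying components into decay in time.

## 1. Introduction

This paper is concerned with a viscous, perfectly conducting gas which fills $\mathbb R^3$ and does not conduct heat. Its motion is governed by

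$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad (t,x)\in\mathbb R_+\times\mathbb R^3,\\
\rho D_tu-\mathcal Lu+\nabla P=B\cdot\nabla B-\frac12\nabla|B|^2,\\
D_tP+\gamma P\operatorname{div}u=\vartheta\Psi,\\
D_tB=B\cdot\nabla u-B\operatorname{div}u,\qquad \operatorname{div}B=0.
\end{cases}\tag{1.1}
$$

Here $\rho,u,P,B$ are the density, velocity, pressure and magnetic field, $D_t=\partial_t+u\cdot\nabla$, and

$$\mathcal L=\mu\Delta+(\mu+\mu')\nabla\operatorname{div},\qquad \Psi=\tfrac\mu2|\nabla u+\nabla u^T|^2+\mu'(\operatorname{div}u)^2 .$$

The constants satisfy $\mu>0$, $2\mu+\mu'>0$, $\gamma\ge1$ and $\vartheta\ge0$. The choice $\vartheta=\gamma-1$ gives the polytropic ideal gas with zero heat conductivity. The choice $\vartheta=0$, $P=\bar P\rho^\gamma$ gives the isentropic system.

After a rotation and a scaling, any constant state at rest with $B\neq0$ becomes $(\rho,u,P,B)=(1,0,\bar P,e_1)$ with $\bar P>0$. Put $p=P-\bar P$, $b=B-e_1$, $c^2=\gamma\bar P$, $U=(p,u,b)$ and $V=(p,b)$. Then

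$$
\begin{cases}
\partial_tp+c^2\operatorname{div}u=-u\cdot\nabla p+R_p=:N_p,\\
\partial_tu-\mathcal Lu-F=\operatorname{div}G+(\rho^{-1}-1)M-u\cdot\nabla u=:N_u,\\
\partial_tb-\partial_1u+e_1\operatorname{div}u=-u\cdot\nabla b+R_b=:N_b,
\end{cases}\tag{1.2}
$$

where

$$
\begin{gathered}
F=\partial_1b-\nabla(p+b_1),\qquad G=b\otimes b-\tfrac12|b|^2\mathbb I,\qquad M=\mathcal Lu+F+\operatorname{div}G,\\
R_p=-\gamma p\operatorname{div}u+\vartheta\Psi,\qquad R_b=b\cdot\nabla u-b\operatorname{div}u .
\end{gathered}
$$

The entropy is measured by $\sigma=n/\rho-1$, where $n=(P/\bar P)^{1/\gamma}$. It satisfies

$$D_t\sigma=(1+\sigma)S,\qquad S=\frac{\vartheta\Psi}{\gamma P},\qquad \rho^{-1}-1=\sigma+\rho^{-1}(1-n).\tag{1.3}$$

Thus $\sigma$ has no reason to decay, and it enters (1.2) only through the product $\sigma M$.

The stabilizing effect of a background field on non-resistive flows has been studied extensively. For incompressible fluids, Lin, Xu and Zhang [10] and Xu and Zhang [17] obtained global small solutions in two and three dimensions, under an admissibility condition on the initial field. Abidi and Zhang [1] removed this condition in three dimensions.

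For compressible fluids, the problem in $\mathbb R^2$ was treated by Wu and Wu [14] and recently by Zhu [19]. A $2\frac12$-dimensional system was treated by Dong, Wu and Zhai [4]. In three dimensions, Tan and Wang [12] considered a slab crossed by the field, and Wu and Zhai [15] considered the torus with a Diophantine field. Qiao, Sun, Wu and Xu [11] recently treated the full system without heat conduction, again for a Diophantine field. These three-dimensional results rely on Poincaré-type inequalities along the field, which fail in the whole space. To our knowledge, the Cauchy problem in $\mathbb R^3$ has remained open even for the isentropic system.

The obstruction is already visible at the linear level. The left side of (1.2) violates the Shizuta–Kawashima condition on the whole plane $\xi_1=0$, and near this plane it has eigenvalues comparable to $-\xi_1^2/|\xi|^2$. A localized perturbation therefore spreads along the field like a one-dimensional heat kernel, and one expects

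$$\|V\|_{L^2}\sim t^{-1/4},\qquad \|V\|_{L^\infty}\sim t^{-1/2},\qquad \|\nabla u\|_{L^\infty}\sim t^{-1}.$$

The last rate is not integrable. At these rates the quadratic terms are critical, so not even a logarithm can be lost.

Our treatment of the entropy draws on the work of Deng and Yang [3] on thermal non-equilibrium flows. Following Zeng [18], they take the pressure as an unknown, so that the non-decaying entropy decouples linearly. They estimate the decaying part by the Green's function together with energy estimates. The time decay missing from products with the entropy is then recovered from the fact that *the entropy stays localized in space*.

We apply this idea to $\sigma$, whose $L^1$ bound lets the product $\sigma M$ inherit the $L^\infty$ decay rate of $M$. A second non-decaying component is the magnetic field frozen into the fluid. In Lagrangian coordinates it is described by a localized, non-decaying vector field $f$. We write $f$ as a derivative along the field lines plus a remainder of size $t^{-1/4}$ in $L^2$. The derivative is absorbed into the fluid displacement, and the corrected displacement serves as a multiplier which yields the sharp decay.

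The use of the displacement comes from [10, 17], and a correction of it already appears in [1]. Our correction depends on time and on the solution. Letting an antiderivative grow, in order to obtain a critical rate without loss, is an idea from the stability theory of contact waves [7]. We also use slowly growing top-order norms as in [11, 12], negative Sobolev norms as in [6], and time-inside-frequency norms as in [2].

Let $\Omega_i=(i,i+1)\times\mathbb R^2$, and for $\phi\in H^m(\mathbb R^3)$ let

$$\|\phi\|_{\mathcal A^m}=\sum_{i\in\mathbb Z}\|\phi\|_{H^m(\Omega_i)} .$$

Let $X(t,y)$ be the flow of $u$, with $X(0,y)=y$. Our first main result is the following.

**Theorem 1.1 (Global Existence and Decay).** *There are $\varepsilon_*,C>0$, depending only on $\mu,\mu',\gamma,\vartheta,\bar P$, with the following property. If $\operatorname{div}b_0=0$ and*

$$\varepsilon:=\|(\rho_0-1,U_0)\|_{L^1}+\|(\rho_0-1,U_0)\|_{\mathcal A^7}\le\varepsilon_*,$$

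*then (1.1) has a unique global solution with $(\rho-1,U)\in C([0,\infty);H^7)$ and $u\in L^2_{\rm loc}([0,\infty);H^8)$. For all $t\ge0$,*

$$
\begin{gathered}
\|U(t)\|_{H^5}\le C\varepsilon(1+t)^{-1/4},\qquad \|U(t)\|_{W^{1,\infty}}\le C\varepsilon(1+t)^{-1/2},\\
\|U(t)\|_{H^7}\le C\varepsilon(1+t)^{1/8},\qquad \int_t^{2t+1}\|u(s)\|_{W^{2,\infty}}^2\,ds\le C\varepsilon^2(1+t)^{-1},\\
\|\rho(t)-1\|_{H^3}+\|\nabla X(t)-\mathbb I\|_{W^{2,\infty}}\le C\varepsilon .
\end{gathered}
$$

*Moreover, $\sigma(t,X(t,\cdot))$ converges in $H^7$ as $t\to\infty$.*

**Remark 1.1.** The hypothesis holds if $\langle x\rangle^2(\rho_0-1,U_0)$ is small in $H^7$. The flow map stays uniformly bi-Lipschitz, although our bound on $\|\nab u\|_{L^\infty}$ is not integrable in time. We do not claim that the growth of the $H^7$ norm actually occurs.

Our second result shows that the rate $1/4$ cannot be improved.

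**Theorem 1.2 (Sharpness).** *Let $(\rho_0-1,U_0)=\delta(\rho^1,p^1,u^1,b^1)$, where the profile is fixed, belongs to $C_c^\infty$, and satisfies $\operatorname{div}b^1=0$. Suppose that*

$$\mathfrak m(x_2,x_3):=\int_{\mathbb R}(b^1-c^{-2}p^1e_1)\,dx_1\not\equiv0 .$$

*Then there is $c_0>0$ such that, for all sufficiently small $\delta>0$,*

$$\|V(t)\|_{L^2}\ge c_0\delta(1+t)^{-1/4}\qquad\text{for all }t\ge0 .$$

Section 2 collects the linear estimates and the computational lemmas. Theorems 1.1 and 1.2 are proved in Sections 3 and 4. The proofs of the lemmas of Section 2 are left to two appendices.

**Notations.** We write $x=(x_1,x')$, $\xi=(\xi_1,\xi')$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. A hat denotes the Fourier transform in $x$. The inner product of $H^j$ is $(\cdot,\cdot)_j$, and $\|\phi\|_{-1,j}=\|\phi\|_{\dot H^{-1}}+\|\phi\|_{H^j}$. We also set $N_V=(N_p,N_b)$ and $R_V=(R_p,R_b)$.

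Throughout, $\tau=1+t$ and $I_t=\{s\ge0:\ \tau/2\le1+s\le\tau\}$. For a function $g$ on $[0,T]$ and $q\in\{1,2,\infty\}$,

$$g=\mathcal O_q(A\tau^{-\nu})\quad\text{means}\quad \|g\|_{L^q(I_t)}\lesssim A\tau^{1/q-\nu}\ \text{ for all }t\le T .$$

Constants never depend on $T$. These symbols multiply according to Hölder's inequality, and $\mathcal O_\infty\subset\mathcal O_2\subset\mathcal O_1$. If $g=\mathcal O_1(A\tau^{-\nu})$, then $\int_0^t|g|\lesssim A\tau^{1-\nu}$ for $\nu<1$, and $\int_0^t|g|\lesssim A$ for $\nu>1$.

## 2. Preliminaries: Green's Function and Computational Lemmas

### 2.1. Green's Function

For functions of $\xi$ define

$$\|\phi\|_{\mathcal B}=\|\phi\|_{L^1(\mathbb R^3)}+\int_{\mathbb R}\|\phi(\xi_1,\cdot)\|_{L^2(\mathbb R^2)}\,d\xi_1 .$$

The inequalities of Cauchy–Schwarz and Minkowski give

$$
\begin{gathered}
\|\phi\|_{\mathcal B}\lesssim\|\langle\xi\rangle^2\phi\|_{L^2},\qquad \|\phi*\psi\|_{\mathcal B}\le\|\phi\|_{\mathcal B}\|\psi\|_{L^1},\\
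\int\|(\phi*\psi)(\xi_1,\cdot)\|_{L^\infty}\,d\xi_1\le\|\phi\|_{\mathcal B}\|\psi\|_{\mathcal B}.
\end{gathered}\tag{2.1}
$$

For $\tau\ge1$ put

$$\omega(\xi)=\frac{\xi_1^2|\xi|}{|\xi_1|+|\xi|^3}\le1,\qquad w(\xi)=\min\{1,(\omega\tau)^{-1/2}\}.$$

**Lemma 2.1 (Green's function).** *Let $J=[t_0,t_1]$ with $|J|\le\tau$. Suppose that $\operatorname{div}b=0$ and that $U$ solves (1.2) on $J$, with $(N_p,N_u,N_b)$ replaced by $g^{(1)}+(0,g^{(2)},0)$. Then for a.e. $\xi$,*

$$
\begin{aligned}
&\sup_J|\hat U|+|\xi|\,\|\hat u\|_{L^2(J)}+\langle\xi\rangle^{-1}\|\hat F\|_{L^2(J)}\\
&\qquad\lesssim|\hat U(t_0)|+w\tau^{1/2}\|\hat g^{(1)}\|_{L^2(J)}+|\xi|^{-1}\|\hat g^{(2)}\|_{L^2(J)} .
\end{aligned}\tag{2.2}
$$

*The second term on the right may be replaced by $\|\hat g^{(1)}\|_{L^1(J)}$. Moreover, for every function $\phi(\xi)$,*

$$\|\langle\xi\rangle w\phi\|_{\mathcal B}+\big\||\xi|^{-1}\langle\xi\rangle^2w\phi\big\|_{L^1}\lesssim\tau^{-1/4}\|\langle\xi\rangle^4\phi\|_{L^2}.\tag{2.3}$$

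### 2.2. Local Existence and Energy Inequalities

System (1.1) couples a symmetric hyperbolic system with a parabolic one, so the local theory of [8, 13] applies. Suppose that $(\rho_0-1,U_0)\in H^7$, $\inf\rho_0>0$, $\inf P_0>0$ and $\operatorname{div}b_0=0$. Then there is a unique solution with $(\rho-1,U)\in C([0,T];H^7)$ and $u\in L^2(0,T;H^8)$. The time $T>0$ depends only on the $H^7$ norm and on the two lower bounds. Top-order energy identities are justified by mollification in the usual way.

We use Moser's estimates [9] for smooth functions of Sobolev functions, and the bounds

$$
\begin{aligned}
\|\phi\psi\|_{H^j}&\lesssim\|\phi\|_{L^\infty}\|\psi\|_{H^j}+\|\phi\|_{H^j}\|\psi\|_{L^\infty},\\
\|[\partial^\alpha,u\cdot\nabla]\phi\|_{L^2}&\lesssim\|\nabla u\|_{L^\infty}\|\phi\|_{H^j}+\|\phi\|_{L^\infty}\|\nabla u\|_{H^j},\qquad|\alpha|\le j .
\end{aligned}\tag{2.4}
$$

The second bound gives the transport estimate

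$$\frac d{dt}\|\phi\|_{H^j}\lesssim\|\nabla u\|_{L^\infty}\|\phi\|_{H^j}+\|\phi\|_{L^\infty}\|\nabla u\|_{H^j}+\|D_t\phi\|_{H^j}.\tag{2.5}$$

We also use $\|\phi\|_{\dot H^{-1}}\lesssim\|\phi\|_{L^{6/5}}$ and, for $j\ge1$,

$$|(\phi,\psi)_j|\lesssim\min\big\{\|\phi\|_{-1,j-1}\|\nabla\psi\|_{H^j},\ \|\phi\|_{-1,j}\|\nabla\psi\|_{H^{j-1}}\big\},\tag{2.6}$$

$$\|\phi\|_{L^\infty}^2\lesssim\|\phi\|_{H^2}\|\partial_1\phi\|_{H^2},\tag{2.7}$$

$$\|\phi\psi\|_{\mathcal A^7}\lesssim\|\phi\|_{H^7}\|\psi\|_{H^2}+\|\phi\|_{H^2}\|\psi\|_{H^7}.\tag{2.8}$$

Inequality (2.7) combines Agmon's inequality in $x_1$ with $H^2(\mathbb R^2)\subset L^\infty$. Inequality (2.8) follows from the product estimate on each $\Omega_i$ and Cauchy–Schwarz in $i$.

### 2.3. Computational Lemmas

**Lemma 2.2 (Composition).** *Let $\Phi$ be a diffeomorphism of $\mathbb R^3$ with $\|\nabla\Phi-\mathbb I\|_{L^\infty}\le1/2$. For $l\ge2$,*

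$$\|\nabla^l(\phi\circ\Phi)\|_{L^2}\lesssim\|\nabla^l\phi\|_{L^2}+\|\nabla\phi\|_{L^\infty}\|\nabla^l\Phi\|_{L^2}.$$

The next lemma turns spatial localization into a gain.

**Lemma 2.3 (Integration along field lines).** *Let $f$ be a vector field with $\|f\|_{\mathcal A^7}$ sufficiently small. Let $0<\kappa\le1$, $m\in\{6,7\}$ and $g\in\mathcal A^m$. Then the equation*

$$(e_1+f)\cdot\nabla h+\kappa h=g$$

*has a unique solution in $H^1(\mathbb R^3)$. Uniformly in $\kappa$, it satisfies*

$$\sup_i\|h\|_{H^m(\Omega_i)}+\kappa^{1/2}\|h\|_{H^m}+\kappa\|h\|_{\mathcal A^m}\lesssim\|g\|_{\mathcal A^m}.$$

## 3. Global Existence and Decay Estimates: Proof of Theorem 1.1

Let $Y(t,x)=x-X^{-1}(t,x)$ be the displacement, so that $D_tY=u$ and $Y(0)=0$. Set

$$\nu_5=\tfrac14,\qquad \nu_7=-\tfrac18,\qquad \mathcal D_j=\|\nabla u\|_{H^j}+\|F\|_{H^{j-1}} .$$

From now on $j\in\{5,7\}$. On a given time interval $I$, write $[\phi]_q(\xi)=\|\hat\phi(\cdot,\xi)\|_{L^q(I)}$. Taking $I=I_t$, define

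$$K(t)=\|\langle\xi\rangle[U]_\infty\|_{\mathcal B}+\big\|\langle\xi\rangle^2[u]_2+[F]_2\big\|_{L^1}.$$

The functional to be controlled is

$$\mathcal N(T)=\varepsilon+\sup_{t\le T}\Big\{\sum_j\tau^{\nu_j}\big(\|U(t)\|_{H^j}+\|\mathcal D_j\|_{L^2(I_t)}\big)+\tau^{1/2}K(t)+\|\nabla Y(t)\|_{W^{2,\infty}}\Big\}.$$

It is finite and continuous on the interval of existence. For $K$, this follows from (2.1), dominated convergence, and $[U]_\infty\le|\hat U_0|+\int_0^T|\partial_t\hat U|\,dt$. Also $\mathcal N(0)\lesssim\varepsilon$.

Fix $T$ and assume that $\mathcal N=\mathcal N(T)$ is below a small constant. Put

$$\Lambda=\varepsilon+\mathcal N^2\lesssim\mathcal N .$$

We shall show that $\mathcal N^2\lesssim\Lambda\mathcal N$. By definition,

$$
\begin{aligned}
\|U\|_{H^j}&=\mathcal O_\infty(\mathcal N\tau^{-\nu_j}), & \mathcal D_j&=\mathcal O_2(\mathcal N\tau^{-\nu_j-1/2}),\\
\|U\|_{W^{1,\infty}}&=\mathcal O_\infty(\mathcal N\tau^{-1/2}), & \|u\|_{W^{2,\infty}}+\|F\|_{L^\infty}&=\mathcal O_2(\mathcal N\tau^{-1}).
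\end{aligned}\tag{3.1}
$$

Since $\nabla Y$ is small in $W^{2,\infty}$, composition with $X^{\pm1}$ is bounded on $L^1$, $H^l$ and $W^{l,\infty}$ for $l\le3$.

### 3.1. The Non-decaying Components

Let $\beta=B/n-e_1$, and define the Lagrangian quantities

$$\Sigma(t,y)=\int_0^tS(s,X(s,y))\,ds,\qquad f=e^{-\Sigma}(e_1+\beta_0)-e_1 .$$

We have $D_tn+n\operatorname{div}u=nS$, and hence $D_t(B/n)=(B/n)\cdot\nabla u-SB/n$. Integrating this equation and (1.3) along trajectories gives

$$(1+\sigma)\circ X=(1+\sigma_0)e^{\Sigma},\qquad (e_1+\beta)\circ X=(e_1+f)\cdot\nabla X .\tag{3.2}$$

Thus $(e_1+\beta)\cdot\nabla_x$ corresponds to $(e_1+f)\cdot\nabla_y$. Applying this to $X^{-1}=x-Y$, we get

$$(e_1+\beta)\cdot\nabla Y=\beta-f\circ X^{-1}.\tag{3.3}$$

**Lemma 3.1.** *The following estimates hold:*

$$\|\rho-1\|_{L^\infty}\lesssim\mathcal N,\qquad \|(\nabla Y,\rho-1)\|_{H^j}\lesssim\mathcal N\tau^{1/2-\nu_j},\tag{3.4}$$

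$$\|(\partial_t\Sigma,\partial_tf)\|_{\mathcal A^7}=\mathcal O_1(\mathcal N^2\tau^{-9/8}),\qquad\|\Sigma\|_{L^1}\lesssim\mathcal N^2,\qquad\|f\|_{\mathcal A^7}\lesssim\Lambda,\tag{3.5}$$

$$\|\sigma\|_{L^1}+\|\sigma\|_{H^3}\lesssim\Lambda,\qquad\|\partial_t\sigma\|_{H^2}=\mathcal O_1(\Lambda\tau^{-1}).\tag{3.6}$$

*Proof.* The first bound follows from $\rho=(\rho_0\circ X^{-1})\det(\mathbb I-\nabla Y)$. Next,

$$D_t\partial_iY=\partial_iu-\partial_iu\cdot\nabla Y,\qquad D_t\rho=-\rho\operatorname{div}u .$$

Let $A=\sup_{t\le T}\tau^{\nu_j-1/2}\|(\nabla Y,\rho-1)\|_{H^j}$, which is finite. By (2.5) and (3.1), the time derivative of $\|(\nabla Y,\rho-1)\|_{H^j}$ is bounded by $\mathcal O_1(\mathcal N(1+A)\tau^{-\nu_j-1/2})$. Since $\nu_j+1/2<1$, integration gives $A\lesssim\mathcal N(1+A)$. This proves (3.4).

Apply Lemma 2.2 to $X-\mathrm{id}=Y\circ X$ and absorb the last term. This gives $\|\nabla X-\mathbb I\|_{H^7}\lesssim\mathcal N\tau^{5/8}$. Let $\phi$ be either $\nabla u$ or $\nabla u/P$. By (3.1) and (2.4),

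$$\|\phi\|_{H^2}=\mathcal O_2(\mathcal N\tau^{-3/4}),\quad \|\phi\|_{H^7}=\mathcal O_2(\mathcal N\tau^{-3/8}),\quad \|\nabla\phi\|_{L^\infty}=\mathcal O_2(\mathcal N\tau^{-1}).$$

By Lemma 2.2, the first two bounds also hold for $\phi\circ X$. Now $\partial_t\Sigma=S\circ X$ is bilinear in these two compositions. So (2.8) gives $\|\partial_t\Sigma\|_{\mathcal A^7}=\mathcal O_1(\mathcal N^2\tau^{-9/8})$, which is integrable in time. Likewise $\|\partial_t\Sigma\|_{L^1}=\mathcal O_1(\mathcal N^2\tau^{-3/2})$. Since $\mathcal A^7$ is an algebra and $\partial_tf=-(e_1+f)\partial_t\Sigma$, we obtain (3.5).

The first part of (3.6) follows from (3.2) and (3.5). The second follows from

$$\|\partial_t\sigma\|_{H^2}\lesssim\|u\|_{W^{2,\infty}}\|\sigma\|_{H^3}+\|\nabla u\|_{H^2}^2 .\qquad\square$$

### 3.2. Basic Energy Estimates

**Lemma 3.2.** *The nonlinear terms satisfy*

$$\|M\|_{H^{j-1}}=\mathcal O_2(\mathcal N\tau^{-\nu_j-1/2}),\qquad\|M\|_{L^\infty}=\mathcal O_2(\mathcal N\tau^{-1}),\tag{3.7}$$

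$$\|N_u\|_{-1,j-1}=\mathcal O_2(\mathcal N^2\tau^{-\nu_j-1/2}),\qquad \|N_V\|_{\dot H^{-1}}=\mathcal O_2(\mathcal N^2\tau^{-1}),\tag{3.8}$$

$$\|(N_V,u\cdot\nabla u)\|_{H^{j-1}}=\mathcal O_2(\mathcal N^2\tau^{-\nu_j-1}),\qquad\|R_V\|_{H^j}=\mathcal O_1(\mathcal N^2\tau^{-\nu_j-1}).\tag{3.9}$$

*Proof.* We have $\|G\|_{H^j}\lesssim\|b\|_{L^\infty}\|b\|_{H^j}\lesssim\mathcal N^2\tau^{-\nu_j-1/2}$ and $\|\nabla G\|_{L^\infty}\lesssim\mathcal N^2\tau^{-1}$. These give (3.7). By (2.4),

$$
\begin{aligned}
\|(N_V,u\cdot\nabla u)\|_{H^{j-1}}&\lesssim\|u\|_{W^{1,\infty}}\|U\|_{H^j}+\|V\|_{L^\infty}\|\nabla u\|_{H^j},\\
\|R_V\|_{H^j}&\lesssim\|\nabla u\|_{L^\infty}\big(\|V\|_{H^j}+\|\nabla u\|_{H^j}\big)+\|V\|_{L^\infty}\|\nabla u\|_{H^j}.
\end{aligned}
$$

These give (3.9).

For (3.8), the bounds (3.4) and (3.7) yield

$$\|(\rho^{-1}-1)M\|_{H^{j-1}}\lesssim\mathcal N\|M\|_{H^{j-1}}+\mathcal N\tau^{1/2-\nu_j}\|M\|_{L^\infty}=\mathcal O_2(\mathcal N^2\tau^{-\nu_j-1/2}).$$

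By (1.3) and (3.6), $\|\rho^{-1}-1\|_{L^3}\lesssim\mathcal N$. Hence

$$\|N_u\|_{\dot H^{-1}}\lesssim\|G\|_{L^2}+\mathcal N\|M\|_{L^2}+\|u\|_{L^3}\|\nabla u\|_{L^2}=\mathcal O_2(\mathcal N^2\tau^{-3/4}).$$

Finally, write $u\cdot\nabla V=\operatorname{div}(u\otimes V)-V\operatorname{div}u$. Then

$$\|N_V\|_{\dot H^{-1}}\lesssim\big(\|V\|_{L^3}+\|\nabla u\|_{L^3}\big)\|\nabla u\|_{L^2}=\mathcal O_2(\mathcal N^2\tau^{-1}).\qquad\square$$

**Lemma 3.3.** *There are functionals $\mathcal E_j\approx\|U\|_{H^j}^2$ and a constant $c_1>0$ such that*

$$\frac d{dt}\mathcal E_j+c_1\mathcal D_j^2\le\mathcal O_1(\mathcal N^3\tau^{-2\nu_j-1}).\tag{3.10}$$

*Moreover,*

$$\|U(t)\|_{H^7}^2+\int_0^t\mathcal D_7^2\,ds\lesssim\Lambda\mathcal N\tau^{1/4},\tag{3.11}$$

$$\|U(t)\|_{\dot H^{-1}}^2+\int_0^t\|u\|_{L^2}^2\,ds\lesssim\Lambda^2\tau^{1/2}.\tag{3.12}$$

*Proof.* Take the $H^j$ inner product of (1.2) with $(c^{-2}p,u,b)$. The first-order linear terms cancel, and $-(\mathcal Lu,u)_j\gtrsim\|\nabla u\|_{H^j}^2$. By (2.4) and (2.6), the right side is bounded by a constant times

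$$\|N_u\|_{-1,j-1}\|\nabla u\|_{H^j}+\big(\|\nabla u\|_{L^\infty}\|V\|_{H^j}+\|V\|_{L^\infty}\|\nabla u\|_{H^j}+\|R_V\|_{H^j}\big)\|V\|_{H^j}.$$

This is $\mathcal O_1(\mathcal N^3\tau^{-2\nu_j-1})$. Next,

$$-\frac d{dt}(u,F)_{j-1}+\|F\|_{H^{j-1}}^2=-(\mathcal Lu+N_u,F)_{j-1}-(u,\partial_tF)_{j-1}.$$

Since $F$ consists of first derivatives of $V$, an integration by parts gives

$$|(u,\partial_tF)_{j-1}|\lesssim\|\nabla u\|_{H^{j-1}}\big(\|\nabla u\|_{H^{j-1}}+\|N_V\|_{H^{j-1}}\big).$$

Hence (3.10) holds, for a small fixed $\delta_0>0$, with

$$\mathcal E_j=c^{-2}\|p\|_{H^j}^2+\|u\|_{H^j}^2+\|b\|_{H^j}^2-\delta_0(u,F)_{j-1}.$$

Integrating (3.10) with $j=7$ gives (3.11).

For (3.12), use Lemma 2.1 on $[0,t]$ with $g^{(1)}=(N_p,N_u,N_b)$, $g^{(2)}=0$ and the $L^1(J)$ bound. Divide by $|\xi|$ and take the $L^2_\xi$ norm. By Minkowski's inequality and (3.8), the right side is $\lesssim\varepsilon+\mathcal N^2\tau^{1/4}$. $\square$

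### 3.3. Compensation for the Frozen-in Field

The field $f$ in (3.3) does not decay, but it is localized by (3.5). Let $h(t,\cdot)$ be the solution of

$$(e_1+f)\cdot\nabla h+\tau^{-1/2}h=f$$

given by Lemma 2.3. Define the corrected displacement

$$Z=Y+\tilde h,\qquad \tilde h=h\circ X^{-1}.$$

By (3.3),

$$D_tZ=u+D_t\tilde h,\qquad (e_1+\beta)\cdot\nabla Z=\beta-\tau^{-1/2}\tilde h .\tag{3.13}$$

The non-decaying term of (3.3) has been replaced by a decaying one.

**Lemma 3.4.** *We have*

$$\|\tilde h\|_{W^{3,\infty}}\lesssim\Lambda,\qquad\|\tilde h\|_{H^6}\lesssim\Lambda\tau^{1/4},\qquad\|D_t\tilde h\|_{H^6}=\mathcal O_1(\Lambda\tau^{-3/4}).\tag{3.14}$$

*In particular, $\|\nabla Z\|_{L^\infty}\lesssim\mathcal N$ and $\|\nabla Z\|_{H^5}\lesssim\mathcal N\tau^{1/4}$. Furthermore,*

$$\partial_1Z=b-c^{-2}p\,e_1+r_1,\qquad\operatorname{div}Z=-c^{-2}p+r_2,\tag{3.15}$$

*where $\|r_1\|_{H^5}\lesssim\Lambda\tau^{-1/4}$ and $\|r_2\|_{-1,5}\lesssim\Lambda\tau^{1/4}$.*

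*Proof.* Lemma 2.3 and (3.5) give

$$\sup_i\|h\|_{H^7(\Omega_i)}+\tau^{-1/4}\|h\|_{H^7}+\tau^{-1/2}\|h\|_{\mathcal A^7}\lesssim\Lambda .$$

Applied to differences in $t$, the same lemma shows that $h$ is absolutely continuous with values in $\mathcal A^6$. Its derivative solves

$$(e_1+f)\cdot\nabla\partial_th+\tau^{-1/2}\partial_th=\partial_tf-\partial_tf\cdot\nabla h+\tfrac12\tau^{-3/2}h .$$

The right side is $\mathcal O_1(\Lambda\tau^{-1})$ in $\mathcal A^6$. Therefore

$$\|\partial_th\|_{H^6}=\mathcal O_1(\Lambda\tau^{-3/4}),\qquad\|\partial_th\|_{W^{1,\infty}}=\mathcal O_1(\Lambda\tau^{-1}).$$

We have $D_t\tilde h=(\partial_th)\circ X^{-1}$ and $\|\nabla Y\|_{H^5}\lesssim\mathcal N\tau^{1/4}$. So Lemma 2.2 gives (3.14).

By (3.13),

$$r_1=(\beta-b+c^{-2}p\,e_1)-\beta\cdot\nabla Z-\tau^{-1/2}\tilde h .$$

The bracket is a smooth function of $V$ which vanishes to second order. Also

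$$\|\beta\cdot\nabla Z\|_{H^5}\lesssim\|V\|_{L^\infty}\|\nabla Z\|_{H^5}+\|V\|_{H^5}\|\nabla Z\|_{L^\infty}\lesssim\mathcal N^2\tau^{-1/4}.$$

This proves the bound on $r_1$.

Write $r_2=r_0+\operatorname{div}\tilde h$, where $r_0=\operatorname{div}Y+c^{-2}p$. The term $\operatorname{div}\tilde h$ is handled by (3.14). In the equation for $r_0$ the linear terms cancel. With summation over $i$ and $l$, it can be written in the two forms

$$D_tr_0=-\partial_iu_l\,\partial_lY_i+c^{-2}R_p,\qquad\partial_tr_0=-\operatorname{div}(u\cdot\nabla Y)+c^{-2}N_p .$$

We already know that $\|r_0\|_{L^\infty}\lesssim\mathcal N$ and $\|r_0\|_{H^5}\lesssim\mathcal N\tau^{1/4}$. So the first form and (2.5) bound $\frac d{dt}\|r_0\|_{H^5}$ by $\mathcal O_1(\mathcal N^2\tau^{-3/4})$. The second form gives

$$\|\partial_tr_0\|_{\dot H^{-1}}\lesssim\|u\|_{L^\infty}\|\nabla Y\|_{L^2}+\|N_p\|_{\dot H^{-1}}=\mathcal O_1(\mathcal N^2\tau^{-3/4}).$$

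Since $r_0(0)=c^{-2}p_0$, integration in time completes the proof. $\square$

We now use $Z$ as a multiplier.

**Proposition 3.1.** *For $t\le T$,*

$$\|\nabla Z(t)\|_{H^5}^2+\int_0^t\|U\|_{H^5}^2\,ds\lesssim\Lambda\mathcal N\tau^{1/2}.\tag{3.16}$$

*Proof.* Let $Q=-(\mathcal LZ,Z)_5\approx\|\nabla Z\|_{H^5}^2$. Pair the second equation of (1.2) with $Z$, and use $u-\partial_tZ=u\cdot\nabla Z-D_t\tilde h$. This gives

$$
\begin{aligned}
\frac d{dt}\Big(\frac Q2+(u,Z)_5\Big)-(F,Z)_5={}&(u,\partial_tZ)_5+(N_u,Z)_5\\
&+(\mathcal L(u\cdot\nabla Z),Z)_5-(\mathcal LD_t\tilde h,Z)_5 .
\end{aligned}\tag{3.17}
$$

By (3.15),

$$
\begin{aligned}
-(F,Z)_5&=(b,\partial_1Z)_5-(p+b_1,\operatorname{div}Z)_5\\
&=\|b\|_{H^5}^2+c^{-2}\|p\|_{H^5}^2+(b,r_1)_5-(p+b_1,r_2)_5 .
\end{aligned}
$$

Since $\operatorname{div}b=0$, the two parts of $F$ are orthogonal. Hence $\|\nabla(p+b_1)\|_{H^4}\le\|F\|_{H^4}$, and (2.6) gives

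$$|(b,r_1)_5|+|(p+b_1,r_2)_5|\lesssim\|b\|_{H^5}\|r_1\|_{H^5}+\mathcal D_5\|r_2\|_{-1,5}=\mathcal O_1(\Lambda\mathcal N\tau^{-1/2}).$$

The last three terms of (3.17) satisfy

$$
\begin{aligned}
|(N_u,Z)_5|+|(\mathcal LD_t\tilde h,Z)_5|&\lesssim\big(\|N_u\|_{-1,4}+\|D_t\tilde h\|_{H^6}\big)\|\nabla Z\|_{H^5},\\
|(\mathcal L(u\cdot\nabla Z),Z)_5|&\lesssim\big(\|\nabla u\|_{L^\infty}\|\nabla Z\|_{H^5}+\|\nabla Z\|_{L^\infty}\|\nabla u\|_{H^5}\big)\|\nabla Z\|_{H^5}.
\end{aligned}
$$

For the second line, move one derivative of $\mathcal L$ onto $Z$, apply (2.4) to $\phi=\nabla Z$, and integrate the pure transport term by parts. Both right sides are $\mathcal O_1(\Lambda\mathcal N\tau^{-1/2})$. Finally,

$$
\begin{aligned}
|(u,\partial_tZ)_5|&\le\|u\|_{H^5}^2+\|u\|_{H^5}\big(\|u\cdot\nabla Z\|_{H^5}+\|D_t\tilde h\|_{H^5}\big)\\
&\le\|u\|_{H^5}^2+\mathcal O_1(\Lambda\mathcal N\tau^{-1/2}).
\end{aligned}
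$$

Now integrate (3.17) in time. By (3.11) and (3.12),

$$\int_0^t\|u\|_{H^5}^2\,ds\lesssim\Lambda\mathcal N\tau^{1/2},\qquad |(u,Z)_5|\le\frac Q4+C\|u\|_{-1,4}^2\le\frac Q4+C\Lambda\mathcal N\tau^{1/2}.$$

At $t=0$ we have $Z=h(0)$, whose $H^7$ norm is $\lesssim\Lambda$. This proves (3.16). $\square$

**Corollary 3.1.** *For $t\le T$,*

$$\tau^{1/2}\big(\|U(t)\|_{H^5}^2+\|\mathcal D_5\|_{L^2(I_t)}^2\big)+\|\nabla Y(t)\|_{W^{2,\infty}}^2\lesssim\Lambda\mathcal N .\tag{3.18}$$

*Proof.* Multiply (3.10) with $j=5$ by $\tau$ and integrate. By (3.16),

$$\tau\mathcal E_5(t)+\int_0^t(1+s)\mathcal D_5^2\,ds\lesssim\varepsilon^2+\int_0^t\mathcal E_5\,ds+\mathcal N^3\tau^{1/2}\lesssim\Lambda\mathcal N\tau^{1/2}.$$

This gives the first part. By (3.15), it also gives $\|\partial_1Z\|_{H^5}^2\lesssim\Lambda\mathcal N\tau^{-1/2}$. In (2.7) this decay exactly offsets the growth in (3.16):

$$\|\nabla Z\|_{W^{2,\infty}}^2\lesssim\|\nabla Z\|_{H^5}\|\partial_1Z\|_{H^5}\lesssim\Lambda\mathcal N .$$

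Since $Y=Z-\tilde h$, the claim follows from (3.14). $\square$

### 3.4. Uniform Decay and the Products with the Entropy

**Proposition 3.2.** *For $t\le T$, $K(t)\lesssim(\Lambda\mathcal N)^{1/2}\tau^{-1/2}$.*

*Proof.* Using (1.3), split the right side of (1.2) into

$$g^{(1)}=\big(N_p,\ \rho^{-1}(1-n)M-u\cdot\nabla u,\ N_b\big),\qquad g^{(2)}=\operatorname{div}G+\sigma M .$$

By (2.4), (3.1) and (3.7), the product $(1-n)M$ is $\mathcal O_2(\mathcal N^2\tau^{-5/4})$ in $H^4$ and $\mathcal O_2(\mathcal N^2\tau^{-3/2})$ in $L^\infty$. Together with (3.4) and (3.9), this gives

$$\|g^{(1)}\|_{H^4}=\mathcal O_2(\mathcal N^2\tau^{-5/4}).\tag{3.19}$$

If $\tau>4$, let $J=[\tau/4-1,t]$. Choose a Lipschitz cutoff $0\le\chi(s)\le1$ which vanishes at the left end of $J$, equals $1$ on $I_t$, and satisfies $|\chi'|\le4/\tau$. Apply Lemma 2.1 to $\chi U$, adding $\chi'U$ to $\chi g^{(1)}$.

If $\tau\le4$, apply the lemma to $U$ on $J=[0,t]$. In this case $w\ge1/2$.

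In both cases $J$ is covered by at most two intervals $I_{t'}$ with $1+t'\approx\tau$. From now on the brackets $[\cdot]_q$ refer to $J$. We obtain

$$K(t)\lesssim\|\langle\xi\rangle w\phi\|_{\mathcal B}+\big\||\xi|^{-1}\langle\xi\rangle^2w\phi\big\|_{L^1}+\Gamma([g^{(2)}]_2),\tag{3.20}$$

where

$$
\begin{gathered}
\phi=\tau^{1/2}[g^{(1)}]_2+\tau^{-1/2}[U]_2+\mathbf 1_{\tau\le4}|\hat U_0|,\\
\Gamma(\psi)=\big\|\langle\xi\rangle|\xi|^{-1}\psi\big\|_{\mathcal B}+\big\|\langle\xi\rangle^2|\xi|^{-2}\psi\big\|_{L^1}.
\end{gathered}
$$

By (3.19) and (3.16), $\|\langle\xi\rangle^4\phi\|_{L^2}\lesssim(\Lambda\mathcal N)^{1/2}\tau^{-1/4}$. So (2.3) gives the required bound for the first two terms of (3.20). It remains to treat the two parts of $g^{(2)}$.

*The magnetic stress.* We have $[\operatorname{div}G]_2\lesssim\tau^{1/2}|\xi|\,[b]_\infty*[b]_\infty$ and $\|\langle\xi\rangle[b]_\infty\|_{\mathcal B}\lesssim\mathcal N\tau^{-1/2}$. By the second inequality of (2.1),

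$$\|\langle\xi\rangle([b]_\infty*[b]_\infty)\|_{\mathcal B}\lesssim\mathcal N^2\tau^{-1}.$$

By the third, together with the integrability of $|\xi'|^{-1}$ near $0$ in $\mathbb R^2$,

$$\int_{|\xi|\le1}|\xi|^{-1}\,[b]_\infty*[b]_\infty\,d\xi\lesssim\mathcal N^2\tau^{-1}.$$

Hence

$$\Gamma([\operatorname{div}G]_2)\lesssim\mathcal N^2\tau^{-1/2},\qquad \|[M]_2\|_{L^1}\lesssim\mathcal N\tau^{-1/2}.$$

*The entropy.* If $t_0$ is the left end of $J$, then $[\sigma]_\infty\le|\hat\sigma(t_0)|+\int_J|\partial_t\hat\sigma|$. So (3.6) and (2.1) give

$$\|[\sigma]_\infty\|_{\mathcal B}\lesssim\Lambda,\qquad \|[\sigma]_\infty\|_{L^\infty}\lesssim\sup_J\|\sigma\|_{L^1}\lesssim\Lambda .$$

Since $[\sigma M]_2\lesssim[\sigma]_\infty*[M]_2$, it follows that

$$\|[\sigma M]_2\|_{\mathcal B}+\|[\sigma M]_2\|_{L^\infty}\lesssim\Lambda\mathcal N\tau^{-1/2}.$$

On $\{|\xi|\le1\}$, the function $|\xi|^{-2}$ is integrable and $|\xi|^{-1}$ has finite $\mathcal B$ norm. Therefore $\Gamma([\sigma M]_2)\lesssim\Lambda\mathcal N\tau^{-1/2}$.

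Since $\mathcal N^2+\Lambda\mathcal N\lesssim(\Lambda\mathcal N)^{1/2}$, the proof is complete. $\square$

### 3.5. Closure of the Estimates

Combining (3.11), (3.18) and Proposition 3.2, we get $\mathcal N^2\lesssim\Lambda\mathcal N$. That is,

$$\mathcal N(T)\le C\big(\varepsilon+\mathcal N(T)^2\big)$$

whenever $\mathcal N(T)$ is small. For small $\varepsilon_*$, continuity gives $\mathcal N(T)\le2C\varepsilon$ on the whole interval of existence.

By (3.1) and (3.4), the $H^7$ norm of $(\rho-1,U)$ stays bounded on bounded time intervals, while $\rho$ and $P$ stay close to $1$ and $\bar P$. The solution is therefore global.

The stated estimates follow from the definition of $\mathcal N$, from $I_{2t+1}=[t,2t+1]$, and from (3.6) together with $\rho=n/(1+\sigma)$. By (3.5), $\Sigma(t)$ converges in $\mathcal A^7$. So (3.2) shows that $\sigma\circ X$ converges in $H^7$. This proves Theorem 1.1. $\square$

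## 4. Optimality of the Decay Rate: Proof of Theorem 1.2

Here $\mathcal N\lesssim\delta$, and constants may depend on the profile. Put $f^1=b^1-c^{-2}p^1e_1$. By (3.5) and the definition of $f$,

$$\|f(t)-\delta f^1\|_{L^1}\lesssim\delta^2\qquad\text{for all }t\ge0 .\tag{4.1}$$

The function $\mathfrak m$ has compact support and is not zero, so it is not constant. Hence there are $l\in\{2,3\}$ and $\psi\in C_c^\infty(\mathbb R^2;\mathbb R^3)$ with $\int\mathfrak m\cdot\partial_l\psi\,dx'=1$. Take $\varphi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. Fix $t$, let $z=X(t,0)$, and for $L\ge1$ set

$$\Theta(x)=\varphi\big((x_1-z_1)/L\big)\,\partial_l\psi(x'-z').$$

We test (3.3), written as $f\circ X^{-1}=\beta-\partial_1Y-\beta\cdot\nabla Y$, against $\Theta$.

On the support of $f^1$ we have $X(t,y)-z=y+O(\delta)$, and $\det\nabla X=1+O(\delta)$ everywhere. The function $\Theta$ is bounded and Lipschitz uniformly in $L$. So if $L$ is large enough in terms of the support of $f^1$, then (4.1) gives

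$$\int(f\circ X^{-1})\cdot\Theta\,dx=\delta+O(\delta^2).$$

On the other side, $\|\beta\|_{L^2}\lesssim\|V\|_{L^2}\lesssim\delta\tau^{-1/4}$ and $\|\nabla Y\|_{L^2}\lesssim\delta\tau^{1/4}$. Hence

$$\Big|\int\beta\cdot\Theta\,dx\Big|\lesssim L^{1/2}\|V\|_{L^2},\qquad\Big|\int(\beta\cdot\nabla Y)\cdot\Theta\,dx\Big|\lesssim\delta^2 .$$

Exchanging $\partial_1$ and $\partial_l$ by two integrations by parts, we also get

$$\Big|\int\partial_1Y\cdot\Theta\,dx\Big|\lesssim L^{-1/2}\|\nabla Y\|_{L^2}\lesssim\delta L^{-1/2}\tau^{1/4}.$$

Altogether,

$$\delta\le C\big(L^{1/2}\|V(t)\|_{L^2}+\delta L^{-1/2}\tau^{1/4}+\delta^2\big).$$

Choose $L=A\tau^{1/2}$ with $A$ large and fixed, and then take $\delta$ small. The last two terms are absorbed, and the theorem follows. $\square$

## 5. Appendix I: Proof of Lemma 2.1

We use a Lyapunov functional in the manner of [8], with different weights on the solenoidal and potential parts of $F$. Write

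$$\hat F=F^s+F^g,\qquad F^s=i\xi_1\hat b,\qquad F^g=-i\xi(\hat p+\hat b_1).$$

These two vectors are orthogonal, since $\xi\cdot\hat b=0$. Put

$$k_s=\frac{|\xi|}{|\xi_1|+|\xi|^3},\qquad k_g=\langle\xi\rangle^{-2},\qquad W=k_sF^s+k_gF^g,$$

$$\mathcal Q=|\xi|^2|\hat u|^2+k_s|F^s|^2+k_g|F^g|^2 .$$

We have $k_g\le k_s\le|\xi|^{-2}$ and $k_s|\xi_1|+k_g|\xi|\le2\min\{|\xi|,1\}$. Therefore

$$
\begin{gathered}
|W|\lesssim|\hat V|,\qquad|\xi|\,|W|\le\mathcal Q^{1/2},\\
|\partial_tW|\lesssim\min\{|\xi|,1\}\big(|\xi|\,|\hat u|+|\hat g^{(1)}|\big).
\end{gathered}\tag{5.1}
$$

Also $k_s|F^s|^2=\omega|\hat b|^2$ and $\omega\le\min\{1,|\xi|^2\}$, so

$$\mathcal Q\gtrsim|\xi|^2|\hat u|^2+\langle\xi\rangle^{-2}|\hat F|^2+\omega|\hat U|^2 .\tag{5.2}$$

Let $E_0=c^{-2}|\hat p|^2+|\hat u|^2+|\hat b|^2$. The first-order terms cancel in its derivative, so for some $c_2>0$,

$$E_0'+c_2|\xi|^2|\hat u|^2\lesssim|\hat U|\,|\hat g^{(1)}|+|\hat u|\,|\hat g^{(2)}| .$$

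Let $E_1=-\operatorname{Re}(\overline{\hat u}\cdot W)$. By the equation for $\hat u$, orthogonality and (5.1),

$$E_1'+k_s|F^s|^2+k_g|F^g|^2\lesssim|\xi|\,|\hat u|\,\mathcal Q^{1/2}+|\hat U|\,|\hat g^{(1)}|+|\xi|^{-1}|\hat g^{(2)}|\,\mathcal Q^{1/2}.$$

For small $\delta_0>0$, the functional $E=E_0+\delta_0E_1$ is comparable to $|\hat U|^2$. For some $c_3>0$ it satisfies

$$E'+c_3\mathcal Q\lesssim|\hat U|\,|\hat g^{(1)}|+|\xi|^{-2}|\hat g^{(2)}|^2 .$$

Integrate over $J$. The integral of $|\hat U|\,|\hat g^{(1)}|$ is at most $\sup_J|\hat U|\,\|\hat g^{(1)}\|_{L^1(J)}$. By (5.2), it is also bounded by a constant times

$$\min\Big\{\tau^{1/2}\sup_J|\hat U|,\ \omega^{-1/2}\|\mathcal Q\|_{L^1(J)}^{1/2}\Big\}\,\|\hat g^{(1)}\|_{L^2(J)} .$$

Young's inequality now gives both versions of (2.2).

To prove (2.3), note that

$$\frac1\omega=\frac1{|\xi|\,|\xi_1|}+\frac{|\xi|^2}{\xi_1^2}\le\frac{\langle\xi\rangle^2}{\xi_1^2}.$$

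Hence

$$\langle\xi\rangle^{-3}w\le\langle\xi'\rangle^{-2}\min\{1,(\tau^{1/2}|\xi_1|)^{-1}\}.$$

The last factor has norm $\lesssim\tau^{-1/4}$ in $L^2(d\xi_1)$. By Cauchy–Schwarz, this bounds the $\mathcal B$ norm in (2.3), and also the part $|\xi|\ge1$ of the $L^1$ norm.

For $|\xi|\le1$, use spherical coordinates $r=|\xi|$ and $\zeta=\xi_1/|\xi|$. Then

$$
\begin{aligned}
\int_{|\xi|\le1}\frac{w^2}{|\xi|^2}\,d\xi&\lesssim\int_0^1\!\!\int_0^1\Big(\min\Big\{1,\frac1{\tau r^2\zeta}\Big\}+\min\Big\{1,\frac1{\tau\zeta^2}\Big\}\Big)\,dr\,d\zeta\\
&\lesssim\tau^{-1/2}\int_0^1\zeta^{-1/2}\,d\zeta+\tau^{-1/2}\lesssim\tau^{-1/2}.
\end{aligned}
$$

One more application of Cauchy–Schwarz completes the proof. $\square$

## 6. Appendix II: Proofs of the Computational Lemmas

### 6.1. Proof of Lemma 2.2

The derivative $\nabla^l(\phi\circ\Phi)$ is a sum of terms

$$(\nabla^m\phi)\circ\Phi\cdot\nabla^{l_1}\Phi\cdots\nabla^{l_m}\Phi,\qquad l_i\ge1,\quad \sum_il_i=l .$$

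Put $\theta_0=(m-1)/(l-1)$ and $\theta_i=(l_i-1)/(l-1)$. These exponents add up to $1$. The Gagliardo–Nirenberg inequality gives

$$\|\nabla^m\phi\|_{L^{2/\theta_0}}\lesssim\|\nabla\phi\|_{L^\infty}^{1-\theta_0}\|\nabla^l\phi\|_{L^2}^{\theta_0},\qquad\|\nabla^{l_i}\Phi\|_{L^{2/\theta_i}}\lesssim\|\nabla^l\Phi\|_{L^2}^{\theta_i}.$$

The Jacobian of $\Phi$ is bounded above and below. Hölder's and Young's inequalities now give the claim. $\square$

### 6.2. Proof of Lemma 2.3

Put $\theta=(1+f_1)^{-1}$ and $v=\theta(f_2,f_3)$. The equation becomes

$$\partial_1h+v\cdot\nabla'h+\kappa h=\kappa(1-\theta)h+\theta g .\tag{6.1}$$

Regard $y_1$ as time. The energy estimate in $H^m(\mathbb R^2)$ reads

$$\frac d{dy_1}\|h\|_{H^m(\mathbb R^2)}+\kappa\|h\|_{H^m(\mathbb R^2)}\le C\|f\|_{H^7(\mathbb R^2)}\|h\|_{H^m(\mathbb R^2)}+\|\theta g\|_{H^m(\mathbb R^2)}.$$

Moreover,

$$\int\|f\|_{H^7(\mathbb R^2)}\,dy_1\lesssim\|f\|_{\mathcal A^7},\qquad \|\theta g\|_{H^m(\Omega_i)}\lesssim\|g\|_{H^m(\Omega_i)}.$$

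Solve (6.1) with zero data at $y_1=-L$, and let $L\to\infty$. By Gronwall's inequality, the resulting solution satisfies

$$\sup_{i\le y_1\le i+1}\|h\|_{H^m(\mathbb R^2)}\lesssim G_i:=\sum_{l\le i}e^{-\kappa(i-l)}\|g\|_{H^m(\Omega_l)} .$$

The same estimate in $L^2(\mathbb R^2)$ gives uniqueness in $H^1(\mathbb R^3)$.

It remains to bound the derivatives in $y_1$. By approximation we may assume that $f$ and $g$ are smooth with compact support. For $1\le k\le m$, equation (6.1) gives

$$\|\partial_1h\|_{H^{k-1}(\Omega_i)}\lesssim\|f\|_{\mathcal A^7}\|h\|_{H^k(\Omega_i)}+\|h\|_{H^{k-1}(\Omega_i)}+G_i .$$

The first term can be absorbed, because $\|f\|_{\mathcal A^7}$ is small. Induction on $k$ then yields $\|h\|_{H^m(\Omega_i)}\lesssim G_i$.

The sequence $(e^{-\kappa i})_{i\ge0}$ has norms $1$, $O(\kappa^{-1/2})$ and $O(\kappa^{-1})$ in $\ell^\infty$, $\ell^2$ and $\ell^1$. Young's inequality for sequences gives the three bounds. $\square$
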